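\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb R}
\def\<{\langle}
\def\>{\rangle}
\def\tilde{\widetilde}
\def\pr{\mathrm{pr}}

\begin{document}

\title[Regular geodesics and rigidity]{Lyapunov-Perron regular geodesics and the rigidity of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed negatively curved manifold whose dimension equals $4$ or is not divisible by $4$. We prove that the set of Lyapunov-Perron regular vectors of the geodesic flow is meager, unless $M$ is locally symmetric. The main step is a rigidity theorem: if all closed geodesics have the same Lyapunov spectrum, then $M$ is real or complex hyperbolic. The same argument shows that, in every dimension, complex hyperbolic manifolds are characterized by the Lyapunov spectrum of their closed geodesics. No assumption is made on the topology of $M$ or on the pinching of its curvature.
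\end{abstract}


\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a negatively curved locally symmetric space, every geodesic is Lyapunov-Perron (LP) regular, and the Lyapunov exponents are the same for all geodesics. On an arbitrary closed negatively curved manifold $M$, the set $\mathcal R$ of regular unit vectors still has full measure for every invariant probability. We ask whether $\mathcal R$ can be large in the sense of Baire without $M$ being locally symmetric.

We start from a principle of Bochi, Pesin, and Sarig \cite{BPS}. If the regular set of a cocycle over hyperbolic dynamics is not meager, then all periodic orbits share one Lyapunov spectrum. The cocycle is then \emph{completely regular}, and its Oseledets splitting is dominated. For geodesic flows, this reduces our question to a rigidity problem which is not considered in \cite{BPS}: \emph{if all closed geodesics of $M$ have the same Lyapunov spectrum, must $M$ be locally symmetric?}

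A positive answer is predicted by Katok's entropy conjecture, in which only the sum of the positive exponents is assumed constant. That conjecture holds for surfaces \cite{Katok} and near real and complex hyperbolic metrics \cite{Humbert}. The closest results on the problem itself are due to Butler. He solved it when there is a single positive exponent \cite{Butler1}, and when $M$ is homotopy equivalent to a locally symmetric space whose spectrum it shares \cite{Butler2}. Connell, Nguyen, and Spatzier \cite{CNS} obtain nilpotent structures on unstable leaves, assuming that the slow distribution is regular enough. To our knowledge, if there is more than one positive exponent and no model space is given in advance, then the problem has remained open even in dimension four.

We solve the problem when $n=\dim M$ equals $4$ or is not divisible by $4$, and we obtain an all-or-meager dichotomy for $\mathcal R$ in these dimensions (Theorem~\ref{t.dichotomy}). For odd $n$ this needs little beyond \cite{Butler1}; the new cases are the even ones. They follow from a result valid in all dimensions (Theorem~\ref{t.rigidity}): the answer is positive if the smallest positive exponent has multiplicity at least $n-2$. In particular, the topological hypothesis of \cite{Butler2} is unnecessary for the complex hyperbolic spectrum (Corollary~\ref{c.complex}). For $n=8,12,16,\dots$ we do not solve the problem in full.

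The difficulty is that complete regularity provides a slow unstable distribution which is only H\"older continuous. We first prove that this distribution is conformal and that it connects any two points of the sphere at infinity. We then expand its holonomy around a small stable-unstable quadrilateral (Proposition~\ref{p.expansion}). The non-smooth parts of the stable and unstable slow distributions enter this expansion through a matrix of rank one. No such matrix is tangent to the conformal group, so one of the two distributions is smooth. From it we reconstruct the Heisenberg group, and finally the symmetric space.

\section{Preliminaries}

\subsection{Geodesic flows}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n$ and negative sectional curvature. Let $\Gamma=\pi_1(M)$, and let $\varphi^t$ be the geodesic flow on the unit tangent bundle $V$. It is a mixing Anosov flow that preserves a contact form $\alpha$; see \cite{FH} for the standard facts. The bundles $E^u,E^s$ are H\"older, and the strong leaves $W^u(x),W^s(x)$ are uniformly $C^\infty$. The flip $x\mapsto-x$ exchanges stable and unstable objects, so we prove statements for one of them only.

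We lift everything to the universal cover without changing notation. A vector $x$ has endpoints $x^\pm\in\partial\tilde M$. The map $y\mapsto y^+$ identifies $W^u(x)$ with $\partial\tilde M\setminus\{x^-\}$. Thus any two unstable leaves are related by a \emph{boundary holonomy} $h$, defined away from at most one point by $h(y)^+=y^+$.

Let $y\in W^u(x)$ and $z\in W^s(x)$, with $y^+\ne z^-$. The geodesic from $z^-$ to $y^+$ meets $W^s(y)$ at a vector $w'$, and it meets $W^u(z)$ at $w=h(y)$. The \emph{temporal distance} $\Delta=\Delta_x(y,z)$ is defined by $w=\varphi^\Delta w'$. It is invariant under the flow. In terms of Gromov products,
\begin{equation}\label{e.Gromov}
\Delta_x(y,z)=2\big[(y^+|z^-)+(x^+|x^-)-(x^+|z^-)-(y^+|x^-)\big].
\end{equation}
In particular, for $z,z'\in W^s(x)$,
\begin{equation}\label{e.additive}
\Delta_x(y,z')=\Delta_x(y,z)+\Delta_z(w,z').
\end{equation}

Fix a small $\varrho_0>0$. The \emph{size} of $y\in W^u(x)$ is $|y|=|y|_x=e^{-t}$, where $t$ is the time at which $\varphi^tx$ and $\varphi^ty$ are at distance $\varrho_0$ in their leaf. Sizes in $W^s(x)$ are defined by reversing time. The product $|y||z|$ is invariant under the flow.

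Throughout, $\delta$ denotes an arbitrarily small positive number. Constants implicit in $O(\cdot)$ may depend on $\delta$ and on similar exponents, but not on the base point.

\subsection{Regularity}

We let $\mathcal R\subset V$ be the set of LP-regular points of the cocycle $D\varphi^1$, as defined in \cite{BPS}. A cocycle is \emph{completely regular} if all points are regular and have the same spectrum. The spectrum of a closed geodesic of length $\ell$ consists of the numbers $\ell^{-1}\log|\rho|$, with multiplicities, where $\rho$ runs over the eigenvalues of its Poincar\'e map.

By \cite[Theorem~4.3]{BPS}, the regular set is meager whenever there are two disjoint invariant compact sets, with dense stable sets, over which the cocycle is completely regular with different spectra. Closed orbits of $\varphi^t$ have dense stable sets, and the cocycle over each of them is completely regular. This gives:

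\begin{proposition}\label{p.Baire}
If $\mathcal R$ is not meager, then all closed geodesics have the same Lyapunov spectrum.
\end{proposition}

\subsection{Bundles with one exponent}

Let $E\subset E^u$ be a H\"older invariant subbundle on which $\frac1t\log|D\varphi^tv|$ converges to a constant, uniformly over unit vectors $v$. Then $E$ has linear \emph{holonomies}
\[
H^s_{x,z}=\lim_{t\to+\infty}D\varphi^{-t}\circ I_{\varphi^tx,\varphi^tz}\circ D\varphi^t\colon E(x)\to E(z),\qquad z\in W^s(x),
\]
and similarly $H^u_{x,y}$ for $y\in W^u(x)$. Here $I$ is any H\"older family of identifications between nearby fibers. The holonomies are H\"older and do not depend on $I$. We use the following part of the amenable reduction theorem of Kalinin and Sadovskaya \cite[Theorem~3.4]{KS}; see \cite[\S2]{Butler1} for flows.

\begin{proposition}\label{p.amenable}
After passing to a finite cover of $V$, the bundle $E$ contains a nonzero continuous subbundle $L$ with a continuous conformal structure, both invariant under the flow and the holonomies.
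\end{proposition}

If $n\ge3$, the finite cover is the unit tangent bundle of a finite cover of $M$. Passing to it affects neither our hypotheses nor our conclusions.

\subsection{Three rigidity theorems}

\begin{theorem}[Butler \cite{Butler1}]\label{t.Butler}
If $n\ge3$ and every closed geodesic has a single positive Lyapunov exponent, then $M$ has constant curvature.
\end{theorem}

\begin{theorem}[Capogna--Cowling \cite{CC}, Cowling--Ottazzi \cite{CO}]\label{t.Liouville}
Let $G$ be a nonabelian Carnot group with a left-invariant sub-Riemannian metric. Every $1$-quasiconformal homeomorphism between domains of $G$ is smooth and conformal. If one such map is not the restriction of an affine map, then $G\cup\{\infty\}$ is the ideal boundary of a rank one symmetric space with Iwasawa group $G$, and every such map is induced by an isometry of that space.
\end{theorem}

\begin{theorem}[Hamenst\"adt \cite{Ham}, using \cite{BCG}]\label{t.MLS}
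If $n\ge3$ and $M$ has the same marked length spectrum as a closed negatively curved locally symmetric space, then $M$ is isometric to that space.
\end{theorem}

\section{Completely regular geodesic flows}

\subsection{The main results}

\begin{theorem}\label{t.dichotomy}
Suppose that $n=4$ or that $n$ is not divisible by $4$. The following conditions are equivalent:
\begin{enumerate}
\item $\mathcal R$ is not meager in $V$;
\item all closed geodesics have the same Lyapunov spectrum;
\item $M$ is locally symmetric;
\item $\mathcal R=V$ and the derivative cocycle is completely regular.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t.rigidity}
Let $n\ge3$ be arbitrary. Suppose that all closed geodesics have the same Lyapunov spectrum, and that the smallest positive exponent has multiplicity at least $n-2$. Then, up to scaling, $M$ is real or complex hyperbolic.
\end{theorem}

\begin{corollary}\label{c.complex}
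If $n\ge4$ and the positive exponents of every closed geodesic are $1,\dots,1,2$, then $M$ is complex hyperbolic.
\end{corollary}

Theorem~\ref{t.dichotomy} is deduced from Theorem~\ref{t.rigidity} in Section~\ref{ss.deduction}. Theorem~\ref{t.rigidity} is proved in Section~\ref{s.proof}.

\emph{Until Section~\ref{ss.deduction} we assume that $n\ge3$ and that all closed geodesics have the same spectrum.} Let $\lambda_1<\dots<\lambda_k$ be the positive exponents, and let $d$ be the multiplicity of $\lambda_1$. We scale the metric so that $\lambda_1=1$.

\subsection{Domination}

The next statement is the analogue for flows of a result of DeWitt and Gogolev \cite{DG}; compare \cite[\S3.3]{BPS}.

\begin{proposition}\label{p.domination}
There is a H\"older invariant splitting $E^u=E_1\oplus\dots\oplus E_k$ such that $\frac1t\log|D\varphi^tv|\to\lambda_j$ uniformly over unit vectors $v\in E_j$.
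\end{proposition}

\begin{proof}
Let $N_i(x,t)$ be the norm of the $i$-th exterior power of $D\varphi^t|E^u(x)$, and let $s_i$ be the sum of the $i$ largest exponents. Take a Markov coding, and multiply the return cocycle of this exterior power by $e^{-s_i\tau}$, where $\tau$ is the return time. The top periodic exponents now vanish. So Kalinin's estimate \cite[Theorem~1.3]{Kalinin} gives $N_i(x,t)\le C_\delta e^{(s_i+\delta)t}$.

Fix a large $J$. By specification, for large $t$ there is a point $y$ of period $P\le(2J+2)t$ that shadows $x$ during the times $[-Jt,(J+1)t]$. During $[0,t]$ the two orbits are $e^{-cJt}$-close, after a small time shift. Hence $N_i(y,t)\le N_i(x,t)+1$, if $J$ is large enough. Therefore
\[
e^{s_iP}\le N_i(y,P)\le C_\delta e^{(s_i+\delta)(P-t)}\big(N_i(x,t)+1\big).
\]
It follows that $\frac1t\log N_i(x,t)\to s_i$ uniformly. So each singular value of $D\varphi^t|E^u$ grows at a uniform rate. By \cite[Theorem~A]{BG}, there is a dominated splitting with the stated rates. Such a splitting is H\"older.
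\end{proof}

We call $E_1$ the \emph{slow bundle}. Let $\pr_1$ be the projection onto $E_1$ along $E_2\oplus\dots\oplus E_k$. A $C^1$ curve in an unstable leaf is \emph{horizontal} if it is tangent to $E_1$.

\subsection{Horizontal curves}

The two lemmas below are variants of tools from \cite{Butler1}. We include the proofs.

\begin{lemma}\label{l.pi}
There are uniformly $C^\infty$ maps $\pi_x\colon W^u(x)\to E_1(x)$ such that
\[
\pi_x(x)=0,\qquad \pi_{\varphi^tx}\circ\varphi^t=D\varphi^t\circ\pi_x,\qquad D\pi_x(y)=H^u_{y,x}\circ\pr_1 .
\]
\end{lemma}

\begin{proof}
Using the exponential maps of the leaves, put
\[
\pi_x=\lim_{t\to+\infty}D\varphi^t\circ\pr_1\circ\exp^{-1}_{\varphi^{-t}x}\circ\,\varphi^{-t}.
\]
On a unit ball, the terms of indices $t$ and $t+1$ differ by $O(e^{(1+\delta)t}e^{-2(1-\delta)t})$ in every $C^j$ norm. So the limit exists and is equivariant. Its derivative vanishes on the faster bundles, by domination. On $E_1(y)$ it is the limit that defines $H^u_{y,x}$.
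\end{proof}

\begin{lemma}\label{l.holonomy}
A boundary holonomy $h$ maps horizontal curves to horizontal curves. If $h(y)\in\varphi^\tau W^s(y)$, then it acts on their velocities at $y$ by $D\varphi^\tau\circ H^s$.
\end{lemma}

\begin{proof}
Let $\gamma$ be horizontal, with $\gamma(0)=y$ and $\gamma'(0)=v$. Applying the flow, we may assume that $y'=h(y)$ belongs to the local stable leaf of $y$. Given a small $s$, define $t$ by $|s|=e^{-3t/2}$, and work in a chart around $\varphi^ty$. Below, $c>0$ depends only on the H\"older exponents of the bundles.

The arc $\varphi^t\gamma([0,s])$ is horizontal and has length $O(e^{-(1/2-\delta)t})$. So the vector joining its endpoints equals
\begin{equation}\label{e.chord}
D\varphi^t\pi_y(\gamma(s))+O(e^{-(1/2+c)t}).
\end{equation}
The point $\varphi^ty'$ is $O(e^{-(1-\delta)t})$-close to $\varphi^ty$, and $E^u$ is H\"older. So the arc is $O(e^{-(1/2+c)t})$-close to the leaf $W^u(\varphi^ty')$. Weak stable leaves are uniformly transverse to that leaf. Hence the vector joining $\varphi^ty'$ to $\varphi^th(\gamma(s))$ is also of the form \eqref{e.chord}. Applying $\pi_{\varphi^ty'}$ and pulling back, we get
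\[
\pi_{y'}(h(\gamma(s)))=H^s_{y,y'}\pi_y(\gamma(s))+o(s)=sH^s_{y,y'}v+o(s).
\]
Now pull back the leaf geodesic joining those two points, parametrized by $[0,1]$. We obtain a curve from $y'$ to $h(\gamma(s))$ whose velocity has slow component $O(|s|^{1-2\delta})$ and fast component $o(s)$. Since $E_1$ is H\"older, the component of $h(\gamma(s))-y'$ transverse to $E_1(y')$ is $o(s)$. Thus $(h\circ\gamma)'(0)=H^s_{y,y'}v$. This expression is continuous along $\gamma$.
\end{proof}

A \emph{line} through $x$ with direction $v\in E_1(x)$ is a curve $\gamma\colon\R\to W^u(x)$ such that $\gamma(0)=x$ and $\gamma'(s)=H^u_{x,\gamma(s)}v$. We do not claim that lines are unique. Note that $\pi_x(\gamma(s))=sv$. So, if $v\ne0$, the two half-lines meet only at $x$, and $\gamma(s)^+\to x^-$ as $s\to\pm\infty$.

\begin{proposition}\label{p.slow}
After passing to a finite cover, the following statements hold:
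\begin{enumerate}
\item $E_1$ has a H\"older metric such that $|D\varphi^tv|=e^t|v|$, and the holonomies are isometries for it;
\item $d\ge2$;
\item every $y\in W^u(x)$ is the limit of a horizontal curve $[0,\infty)\to W^u(x)$ that starts at $x$ and has length $O(|y|)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $L\subset E_1$ as in Proposition~\ref{p.amenable}. The bundle $L$ and its conformal structure are H\"older, because they are invariant under the holonomies and the flow. By the Liv\v sic theorem, the conformal class contains a metric with $|D\varphi^tv|=e^t|v|$. The holonomies preserve this metric. By Peano's theorem, lines exist through every point, in every direction belonging to $L$.

Fix $y\in W^u(x)\setminus\{x\}$. Let $x'\in W^s(x)$ satisfy $(x')^-=y^+$, and let $y'\in W^u(x')$ satisfy $(y')^+=x^-$. Take a line through $x'$ with nonzero direction in $L$. One of its halves $\gamma$ avoids $y'$. Its image $h\circ\gamma$ in $W^u(x)$ starts at $x$ and converges to $y$. By Lemma~\ref{l.holonomy}, this image is tangent to $L$, and so $\pi_x(y)\in L(x)$. Since $y$ is arbitrary and $\pi_x$ is a submersion, $L=E_1$. This proves (1).

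Suppose $d=1$. A line in $W^u(x')$ does not fill that leaf. So we can map the whole line by a boundary holonomy into some leaf $W^u(x)$. Both ends of the image converge to the same point. But $\pi_x$ is strictly monotone along the image, a contradiction. This proves (2).

For (3), we may assume $|y|=1$. Then $x,y,x',y'$ vary in a compact set modulo $\Gamma$. Choose the unit direction $v$ of $\gamma$ so that $\<v,\pi_{x'}(y')\>\le0$. Then $\gamma(s)$ stays at a definite distance from $y'$ for all $s\ge0$. The speed of $h\circ\gamma$ is $\exp\Delta_{x'}(\gamma(s),x)$. In formula \eqref{e.Gromov}, based at the footpoint of $x'$, the first three Gromov products are bounded. The last one is at least $\log|\gamma(s)|_{x'}-O(1)\ge\log s-O(1)$. So the speed is $O(\min(1,s^{-2}))$, which is integrable.
\end{proof}

From now on we measure horizontal vectors in this metric. A horizontal curve of length $\ell$ that starts at $x$ consists of points of size $O(\ell)$. Points of size $r\le1$ are at distance $O(r)$ from $x$.

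\subsection{Deduction of Theorem~\ref{t.dichotomy}}\label{ss.deduction}

The implications (3) $\Rightarrow$ (4) $\Rightarrow$ (1) are clear, and (1) $\Rightarrow$ (2) is Proposition~\ref{p.Baire}. Assume (2). If $n=2$, then the Liv\v sic theorem shows that the Liouville measure has maximal entropy, and (3) follows from \cite{Katok}.

Let $n\ge3$. Over a fiber $S^{n-1}$ of $V\to M$, the bundle $E^u$ is isomorphic to $TS^{n-1}$. So $E_1$ defines a continuous field of $d$-planes on this sphere, and $d\ge2$. By \cite[\S27]{Steenrod}, we must have $d=n-1$ if $n$ is odd, and $d\ge n-2$ if $n\equiv2\pmod4$. If $n=4$, then $d\ge2=n-2$. In each case Theorem~\ref{t.rigidity} applies. \qed

\section{The holonomy of a small quadrilateral}

In this section we assume that all closed geodesics have the same spectrum and that $d=n-2\ge2$. Thus $E^u=E_1\oplus E_2$, where $E_2$ is a line bundle with exponent $\mu>1$.

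\subsection{Coordinates}

Let $\omega=\pm d\alpha$; the sign is fixed below. There is a corresponding splitting $E^s=E_1^s\oplus E_2^s$. The form $\omega$ puts $E_j$ and $E^s_j$ in duality, and it vanishes on the other pairs. The duality between $E_1$ and $E_1^s$ is preserved by the holonomies. We give $E_1^s$ the dual metric, and we write $\pi^s_x$ for the stable version of $\pi_x$. Given a base point $x$, we identify $E_1(x)$ and $E_1^s(x)$ with $\R^d$ by dual orthonormal bases. We transport these bases along $W^u(x)$ and $W^s(x)$ by the holonomies.

Fix a periodic point $x_0$, of period $T$. By the resonance normal form theorem \cite{KalNF}, there are coordinates $q=(q_1,q_2)\colon W^u(x)\to E_1(x)\oplus E_2(x)$ with the following properties. They are tangent to the identity at $x$, they depend continuously on $x$ in the $C^\infty$ topology, and in these coordinates
\begin{equation}\label{e.normal}
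\varphi^T(q_1,q_2)=\big(D\varphi^Tq_1,\;D\varphi^Tq_2+P_x(q_1)\big).
\end{equation}
Here $P_x$ is a homogeneous polynomial of degree $\mu$, and $P_x=0$ if $\mu$ is not an integer. The limit formula in Lemma~\ref{l.pi} shows that $q_1=\pi_x$. We denote the coordinates of a point $y$ by $(y_1,y_2)$.

The plane $E_1(y)$ is the graph of a linear functional $B(y)\colon\R^d\to\R$, and
\begin{equation}\label{e.tilt}
B(\varphi^Ty)\circ D\varphi^T=D\varphi^T\circ B(y)+DP_x(y_1).
\end{equation}
Iterating \eqref{e.normal} and \eqref{e.tilt} backwards from size one, we obtain
\begin{equation}\label{e.small}
y_2=O(|y|^{\mu-\delta}),\qquad B(y)=O(|y|^{\mu-1-\delta}),\qquad |y|\le1 .
\end{equation}
The analogous objects on $W^s(x)$ are denoted $p=(p_1,p_2)$ and $A(z)$.

Near $x$, the space of orbits is symplectic, and $W^u(x)$, $W^s(x)$ are transverse Lagrangian submanifolds of it. There is a Darboux chart $(q,p)$, with uniform bounds, in which these are the two axes with the coordinates just chosen. Indeed, first straighten the two submanifolds, and then correct the coordinates on each axis by a cotangent lift. For $|y|,|z|\le1$, the nearby leaves are Lagrangian graphs
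\[
W^u(z)=\{p=\nabla f_z(q)\},\qquad W^s(y)=\{q=\nabla g_y(p)\}.
\]
The functions $f_z,g_y$ are uniformly $C^\infty$ and vanish at $0$. Moreover, $\nabla f_z(0)=z$ and $\nabla g_y(0)=y$. We regard $\pi_z$ as a function of $q$, and $\pi^s_y$ as a function of $p$.

The form $\alpha$ vanishes on strong leaves. So, by Stokes' theorem, $\Delta$ is the symplectic area of the quadrilateral. For the appropriate sign of $\omega$, this means that
\begin{equation}\label{e.area}
\Delta_x(y,z)=f_z(q)+g_y(p)-\<q,p\>,
\end{equation}
where $(q,p)$ is the point at which the two graphs meet.

\subsection{First order estimates}

\begin{lemma}\label{l.estimates}
Let $0<\beta<\min(1,\mu-1)$ and $j\ge0$. If $|y||z|$ is small, then
\begin{align}
\Delta_x(y,z)&=\<y_1,z_1\>+O\big((|y||z|)^{1+\beta}\big),\label{e.Delta}\\
\pi_z(h(y))&=y_1+O\big(|y|\,(|y||z|)^{\beta}\big).\label{e.F}
\end{align}
On a fixed ball around the origin,
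\begin{equation}\label{e.Cj}
\|f_z-\<q_1,z_1\>\|_{C^j}=O(|z|^{1+\beta}),\qquad \|\pi_z-q_1\|_{C^j}=O(|z|^\beta).
\end{equation}
\end{lemma}

\begin{proof}
We will use interpolation: if a family of functions is bounded in every $C^j$ norm and is $O(r^a)$ in $C^0$, then it is $O(r^{a-\delta})$ in $C^j$.

For $|y|\le1$ we have $|w'|_y=O(|z|)$, as one sees by flowing backwards until $z$ has size one. Hence $\nabla f_z=O(|z|)$. So, for every $\sigma\in(-1,0)$,
\begin{equation}\label{e.sigma}
D^2f_z=O(|z|^{1+\sigma}),\qquad D^2g_y=O(|y|^{1+\sigma}).
\end{equation}

Assume \eqref{e.sigma} for some $\sigma>-1$. If $|y|=|z|=r$, then \eqref{e.area} and \eqref{e.small} give
\[
\Delta=\<y,z\>+O(r^{3+\sigma})=\<y_1,z_1\>+O(r^{3+\sigma}+r^{2\mu-\delta}).
\]
All the terms of \eqref{e.Delta} are invariant under the flow. So \eqref{e.Delta} holds for every $\beta<\min\big(\frac{1+\sigma}2,\mu-1\big)$. Next let $|y|\le1$. Then $p=O(|z|)$ and $q=y+O(|z|)$, so \eqref{e.area} gives $\Delta=f_z(y)+O(|z|^2)$. Comparing the two formulas and interpolating, we get the first estimate in \eqref{e.Cj} for all
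\[
\beta<\min\big(\tfrac{1+\sigma}2,\,\mu-1,\,1\big).
\]
In particular, \eqref{e.sigma} holds with any such $\beta$ in place of $\sigma$. Iterating, we reach every $\beta<\min(1,\mu-1)$.

Finally, let $|y|\le1$ and $|z|=r$. Given a unit vector $v$, follow a stable line from $z$ to a point $z'$ with $z_1'=z_1+rv$. Both $|z'|_z$ and $|z'|_x$ are $O(r)$. Applying \eqref{e.Delta} to the three terms of \eqref{e.additive}, we get
\[
\<\pi_z(w),rv\>=\<y_1,rv\>+O(r^{1+\beta}).
\]
This gives \eqref{e.F} for $|y|=1$, and the general case follows by applying the flow. Since $q(w)=y+O(r)$, interpolation also gives the second estimate in \eqref{e.Cj}.
\end{proof}

\subsection{The expansion}

The holonomy of the slow bundle around the quadrilateral is
\[
K=K_x(y,z)=H^s_{z,x}\,H^u_{w,z}\,D\varphi^\Delta\,H^s_{y,w'}\,H^u_{x,y}\in\mathrm{GL}(d,\R).
\]
By Proposition~\ref{p.slow}, it is $e^\Delta$ times an orthogonal matrix. By Lemma~\ref{l.holonomy}, if $\gamma$ is a horizontal curve in $W^u(x)$, then
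\begin{equation}\label{e.derivative}
\frac d{ds}\,\pi_z\big(h(\gamma(s))\big)=K_x(\gamma(s),z)\,\frac d{ds}\,\pi_x(\gamma(s)).
\end{equation}

\begin{proposition}\label{p.expansion}
Let $0<\beta<\min(1,\mu-1)$. There are trilinear forms $C_y=O(|y|^\beta)$ and $C'_z=O(|z|^\beta)$ on $\R^d$, symmetric in their last two arguments, with the following property. If $|y|$ and $|z|$ are $O(r)$, with $r$ small, then for all unit vectors $u,v$,
\[
\<Ku,v\>=\<u,v\>+\big(B(y)u\big)\big(A(z)v\big)+C_y(u;z_1,v)+C'_z(v;y_1,u)+O(r^{1+2\beta}).
\]
\end{proposition}

\begin{proof}
Put $a(p)=\nabla\<u,\pi^s_y\>(p)$ and $b(q)=\nabla\<\pi_z,v\>(q)$. Consider the vector $\hat u=H^s_{y,w'}H^u_{x,y}u\in E_1(w')$. The restriction of $\omega(\hat u,\cdot)$ to $E^s(w')$ is the differential of $\<u,\pi^s_y\>$. In the chart we have $\hat u=(\xi,D^2f_z\,\xi)$ for some $\xi$, and the previous sentence says that
\[
(\mathrm{Id}-D^2g_y\,D^2f_z)\,\xi=a(p).
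\]
On the other hand, $\<Ku,v\>=\<\xi,b(q)\>$. So \eqref{e.Cj} gives
\begin{equation}\label{e.pairing}
\<Ku,v\>=\<a(p),b(q)\>+O(r^{2+2\beta}).
\end{equation}

Taking $z=x$ in this computation, we see that $a(0)=H^u_{x,y}u=(u,B(y)u)$. Let $C_y(u;\cdot,\cdot)$ be the Hessian of $\<u,\pi_y^s\>$ at $0$, restricted to the $p_1$-directions. By \eqref{e.Cj}, the second and third derivatives of $\pi^s_y$ are $O(|y|^\beta)$. By \eqref{e.small} and \eqref{e.Cj}, we have $p=(z_1,0)+O(r^{1+\beta})$. Taylor's formula now gives
\[
a(p)=\Big(u+C_y(u;z_1,\cdot)+O(r^{1+2\beta}),\ B(y)u+O(r^{1+\beta})\Big).
\]
There is a symmetric formula for $b(q)$. Substitute both in \eqref{e.pairing}, and recall that $A$ and $B$ are $O(r^\beta)$.
\end{proof}

\section{Proof of Theorem~\ref{t.rigidity}}\label{s.proof}

The case $d=n-1$ is Theorem~\ref{t.Butler}. Otherwise $d=n-2$, and $d\ge2$ by Proposition~\ref{p.slow}. So we are in the setting of the previous section.

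\subsection{The fast exponent is at most two}

We will use the classical \emph{braid lemma}: a trilinear form that is symmetric in one pair of arguments, and antisymmetric in another pair, is zero. The idea is that, if $\mu>2$, then $K$ agrees to second order with the holonomy of real hyperbolic space. Define
\[
R_0(y,u;z,v)=\<y,z\>\<u,v\>+\<y,v\>\<u,z\>-\<y,u\>\<z,v\> .
\]
This form is symmetric in $(y,u)$, and its symmetric part in $(u,v)$ is $\<y,z\>\<u,v\>$.

\begin{lemma}\label{l.Mobius}
If $\mu>2$, then there is $\varepsilon>0$ such that, for small $|y||z|$ and unit vectors $u,v$,
\[
\<Ku,v\>=\<u,v\>+R_0(y_1,u;z_1,v)+O\big((|y||z|)^{1+\varepsilon}\big).
\]
\end{lemma}

\begin{proof}
By flow invariance, it suffices to consider points $y,z$ of size $O(r)$ and to obtain an error $O(r^{2+2\varepsilon})$. Let $c=\min(\frac12,\mu-2)$, and take $\beta<1$ close to $1$. By \eqref{e.small}, the term with $A$ and $B$ in Proposition~\ref{p.expansion} is $O(r^{2+c})$. So
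\begin{equation}\label{e.K1}
\<Ku,v\>=\<u,v\>+C_y(u;z_1,v)+C'_z(v;y_1,u)+O(r^{2+c}).
\end{equation}
In particular, $K=\mathrm{Id}+O(r^{1+\beta})$. Since $e^{-\Delta}K$ is orthogonal, \eqref{e.Delta} gives
\begin{equation}\label{e.K2}
\<Ku,v\>+\<Kv,u\>=2\big(1+\<y_1,z_1\>\big)\<u,v\>+O(r^{2+c}).
\end{equation}

Apply \eqref{e.K1} and \eqref{e.K2} to $d$ fixed points $z$, of size $O(r)$, with $z_1=re_1,\dots,re_d$. We find that $C_y(u;e_i,v)+C_y(v;e_i,u)$ is a linear function of $y_1$, up to $O(r^{1+c})$. By the braid lemma, this symmetrization is injective on forms that are symmetric in the last two arguments. So $C_y$ itself is a linear function of $y_1$, up to $O(r^{1+c})$. The same holds for $C'_z$ and $z_1$. Hence there is a quadrilinear form $R$, depending on $x$ and $r$, such that
\begin{equation}\label{e.K3}
\<Ku,v\>=\<u,v\>+R(y_1,u;z_1,v)+O(r^{2+c}).
\end{equation}
By \eqref{e.K2}, the form $R-R_0$ is antisymmetric in $(u,v)$, up to $O(r^c)$. It remains to show that $R$ is symmetric in its first two arguments, up to a positive power of $r$. The braid lemma then finishes the proof.

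Let $N=\lceil r^{-c}\rceil$ and $\ell=r/\sqrt N$. Consider a square of side $\ell$ in the $(e_i,e_j)$-plane, with a vertex at $0$, and travel around it $N$ times. Using lines, lift this path to a piecewise horizontal curve $\gamma$ from $x$ to a point $y$. Each circuit starts and ends on the fast leaf $\{q_1=0\}$. By \eqref{e.small}, applied at its starting point, each circuit advances along this leaf by $O(\ell^{\mu-\delta})$. So the total advance is
\[
O(N\ell^{\mu-\delta})=O\big(r^{\mu+c(\mu-2)/2-2\delta}\big).
\]
The flow expands fast leaves by $O(e^{(\mu+\delta)t})$. Therefore $\gamma$ consists of points of size $O(r)$, and
\[
y_1=0,\qquad |y|=O(r^{1+c_1}),\qquad\text{where } c_1=\frac{c(\mu-2)}{4\mu}.
\]

Take $z$ of size $O(r)$ with $z_1=re_l$. By \eqref{e.F},
\[
\pi_z(h(y))=O\big(r^{(1+c_1)(1+\beta)+\beta}\big)=O(r^{3+c_1}),
\]
provided that $\beta$ is close enough to $1$. On the other hand, $\gamma$ has length $O(r^{1-c/2})$, and its projection encloses the area $N\ell^2=r^2$. Integrating \eqref{e.derivative} and using \eqref{e.K3}, we obtain
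\[
\<\pi_z(h(y)),v\>=r^3\big[R(e_i,e_j;e_l,v)-R(e_j,e_i;e_l,v)\big]+O(r^{3+c/2}).
\]
So the bracket is $O(r^{c_1})$, as required.
\end{proof}

\begin{proposition}\label{p.mu}
We have $\mu\le2$.
\end{proposition}

\begin{proof}
Suppose $\mu>2$. Define $Q(y,z)\in\R^d$ by $\<Q(y,z),v\>=\frac12R_0(y,y;z,v)$. Join $x$ to a point $y$ by a horizontal curve as in Proposition~\ref{p.slow}(3), and integrate \eqref{e.derivative}. Since $R_0$ is symmetric in its first two arguments, Lemma~\ref{l.Mobius} gives
\begin{equation}\label{e.ODE}
\pi_z(h(y))=y_1+Q(y_1,z_1)+O(|z|^{1+\varepsilon}),
\end{equation}
for bounded $|y|$ and small $|z|$.

Now choose $y\ne x$ with $y_1=0$. Choose a stable half-line $z(t)$, $t\ge0$, with $z(0)=x$ and unit direction $v$, such that $z(t)^-\ne y^+$ for all $t$. Let $y(t)\in W^u(z(t))$ be the image of $y$ by the boundary holonomy, and let $Y(t)=\pi_{z(t)}(y(t))$. Applying \eqref{e.ODE} with base point $z(t)$, we see that $Y'=Q(Y,v)$. Since $Y(0)=0$, we get $Y\equiv0$. By \eqref{e.additive} and \eqref{e.Delta},
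\[
\frac d{dt}\,\Delta_x(y,z(t))=\<Y(t),v\>=0 .
\]
However, $z(t)^-\to x^+$ as $t\to\infty$. So $\Delta_x(y,z(t))\to-\infty$, by \eqref{e.Gromov}. This is a contradiction.
\end{proof}

\subsection{Smoothness of a slow distribution}

We now take the periodic point $x_0$ as the base point. The next argument tests a function against measures that annihilate polynomials. It is similar in spirit to the use of templates in \cite{TZ}.

\begin{proposition}\label{p.linear}
Either $B(y)$ is a linear function of $y_1$ on $W^u(x_0)$, or $A(z)$ is a linear function of $z_1$ on $W^s(x_0)$.
\end{proposition}

\begin{proof}
Put $\theta=\mu-1\in(0,1]$. Since $\mu\le2$, the term $DP_{x_0}(y_1)$ in \eqref{e.tilt} is linear in $y_1$, possibly zero. Moreover, $B(x_0)=0$. So it suffices to show that $B$ is affine in $y_1$ on the set $\{|y|\le1\}$, or that $A$ has the analogous property.

Suppose that neither holds. Then there are finitely supported signed measures $\nu$ on $\{|y|\le1\}$ and $\nu'$ on $\{|z|\le1\}$ which annihilate the affine functions of $y_1$ and of $z_1$, respectively, and such that
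\[
b=\int B\,d\nu\ne0,\qquad a=\int A\,d\nu'\ne0 .
\]
Let $r=e^{-mT}$. Let $\nu_m$ and $\nu'_m$ be the images of these measures under $\varphi^{-mT}$ and $\varphi^{mT}$. They are supported on points of size at most $r$, and they still annihilate the affine functions. By \eqref{e.tilt}, the corresponding integrals $b_m$ and $a_m$ have norms $r^\theta|b|$ and $r^\theta|a|$.

Integrate the formula of Proposition~\ref{p.expansion}. The terms involving $C$ and $C'$ are linear in $z_1$ or in $y_1$, so they disappear. We are left with
\[
\iint\big\<(K-\mathrm{Id})u,v\big\>\,d\nu_m\,d\nu'_m=(b_mu)(a_mv)+O(r^{1+2\beta}).
\]
Each matrix $K$ here is conformal, and $K-\mathrm{Id}=O(r^{2\beta})$. So $K-\mathrm{Id}$ is at distance $O(r^{4\beta})$ from the linear space $\mathfrak{co}(d)=\R\,\mathrm{Id}\oplus\mathfrak{so}(d)$.

Take $\beta$ close to $\theta$. Then both errors are $o(r^{2\theta})$. Dividing by $r^{2\theta}$ and passing to a subsequence, we obtain a matrix of rank one in $\mathfrak{co}(d)$. But a matrix in $\mathfrak{co}(d)$ is invertible or antisymmetric, and $d\ge2$. So it cannot have rank one.
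\end{proof}

\subsection{Reconstruction of the symmetric space}

Replacing $x_0$ by $-x_0$ if necessary, we may assume that $B(y)u=\eta(y_1,u)$ for some bilinear form $\eta$. Subtracting $\frac12\eta(q_1,q_1)$ from $q_2$, we make $\eta$ antisymmetric. If $\eta=0$, then $q_2$ is constant along horizontal curves, contrary to Proposition~\ref{p.slow}(3). So the product
\[
(q_1,q_2)\cdot(q_1',q_2')=\big(q_1+q_1',\;q_2+q_2'+\eta(q_1,q_1')\big)
\]
turns $W^u(x_0)$ into a Carnot group $G$ of step two. The distribution $E_1$ is the left-invariant horizontal distribution of $G$. Its metric is $|dq_1|$, which is also left-invariant. We identify $\partial\tilde M$ with $G\cup\{\infty\}$.

An element $g\in\Gamma$ acts on $G\setminus\{g^{-1}\infty\}$ as the composition of the map $Dg\colon W^u(x_0)\to W^u(gx_0)$ with a boundary holonomy. By Lemma~\ref{l.holonomy} and Proposition~\ref{p.slow}(1), it sends horizontal curves to horizontal curves. It multiplies their speed by a positive continuous function of the point. The same is true of $g^{-1}$. Hence $g$ is $1$-quasiconformal for the sub-Riemannian distance.

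Some element of $\Gamma$ does not fix $\infty$, and this element is not affine. The second layer of $G$ is one-dimensional. So, by Theorem~\ref{t.Liouville}, $G\cup\{\infty\}$ is the boundary of the complex hyperbolic space $\mathbb H$ of real dimension $d+2=n$. Furthermore, the action of $\Gamma$ is induced by a homomorphism $\rho\colon\Gamma\to\mathrm{Isom}(\mathbb H)$. The group $\Gamma$ is torsion-free, and it acts faithfully, properly, and cocompactly on triples of distinct boundary points. So $M_0=\mathbb H/\rho(\Gamma)$ is a closed manifold with fundamental group $\Gamma$. We normalize its curvature to lie in $[-4,-1]$.

Let $g\in\Gamma$ have translation length $\ell>0$ in $\tilde M$. Replacing $g$ by its inverse if necessary, we may assume that its attracting fixed point belongs to $G$. By the chain rule, the horizontal dilation factor of $g$ at this point can be computed in any unstable leaf. Choose the leaf of a vector tangent to the axis of $g$. There the boundary holonomy is $\varphi^{-\ell}$, so the factor is $e^{-\ell}$. The same computation in $\mathbb H$ gives $e^{-\ell_0}$, where $\ell_0$ is the translation length of $\rho(g)$.

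Thus $M$ and $M_0$ have the same marked length spectrum, and they are isometric by Theorem~\ref{t.MLS}. If we passed to a finite cover, then the original manifold is locally isometric to that cover. This proves Theorem~\ref{t.rigidity}. \qed

\section{Further discussion}

The restriction on the dimension in Theorem~\ref{t.dichotomy} comes only from the topology of plane fields on spheres, which was used to guarantee that $d\ge n-2$. Propositions~\ref{p.Baire}, \ref{p.domination}, and \ref{p.slow} hold for every $n\ge3$. So, in any dimension, if $\mathcal R$ is not meager, then the slow bundle is conformal (on a finite cover) and its rank is at least two.

The essential use of the hypothesis $d\ge n-2$ is in Proposition~\ref{p.linear}. If the fast bundle has higher rank, then $A$ and $B$ are matrices. A product of nonzero matrices can be antisymmetric, or even zero, and so the argument gives no contradiction. We do not know whether Theorem~\ref{t.dichotomy} holds when $n\ge8$ is divisible by $4$. These are the dimensions in which quaternionic and Cayley hyperbolic manifolds occur.

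\end{document}
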